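\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Pb}{\mathbf P}
\newcommand{\F}{\mathcal F}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\bh}{\mathbf h}
\newcommand{\br}{\boldsymbol\rho}
\newcommand{\bt}{\mathbf t}
\title[Correlations on circles and Gaussian moments]{Optimal correlation bounds on lattice circles and Gaussian moments of toral eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
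A circle $|z|^2=n$ with $M$ lattice points carries $O_{m,\eps}(M^{1+\eps})$ nondegenerate zero sums of length $m$. This determines its $k$-fold additive energy, for every $n$, up to an error $O_{k,\eps}(M^{k-2+\eps})$ in which $\eps$ cannot be removed. In particular, the threefold energy is $15M^3-45M^2+O_\eps(M^{1+\eps})$. For arbitrary coefficients, we show that the moments of a normalized real eigenfunction on a flat two-torus are Gaussian up to a fixed power of its largest Fourier coefficient. The constants do not depend on the torus. Hence Bourgain's $L^p$ bounds hold uniformly over all flat two-tori, and eigenfunctions have Gaussian limiting distribution exactly when their largest coefficient tends to zero. The proofs use Vojta's height inequality, recently proved by OpenAI.
\end{abstract}
\maketitle

\section{Introduction}
Let $P_n=\{z\in\Z[i]:|z|^2=n\}$, where $n\ge1$. We assume that $M=|P_n|$ is positive. The $k$-fold additive energy of a finite set $A\subset\C$ is
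\[
 J_k(A)=\#\{z\in A^{2k}:z_1+\dots+z_k=z_{k+1}+\dots+z_{2k}\}.
\]
A relation $z_1+\dots+z_m=0$ is \emph{nondegenerate} if no nonempty proper subsum vanishes. Let $N_m(P_n)$ be the number of ordered nondegenerate relations of length $m$ in $P_n$.

As $P_n=-P_n$, the energy $J_k(P_n)$ counts zero sums of length $2k$. Those that split into $k$ opposite pairs correspond to closed walks of length $2k$ in $\Z^{M/2}$. Their number is a polynomial
\[
 T_k(M)=(2k-1)!!\Bigl(M^k-\tbinom k2M^{k-1}+\cdots\Bigr),\qquad T_3(M)=15M^3-45M^2+40M.
\]
Our first theorem bounds the number of all other zero sums, on every circle.

\begin{theorem}\label{thm:main}
For all $m\ge2$, $k\ge3$, $\eps>0$ and $n\ge1$,
\begin{equation}\label{eq:main}
 N_m(P_n)\le C_{m,\eps}M^{1+\eps},\qquad
 0\le J_k(P_n)-T_k(M)\le C_{k,\eps}M^{k-2+\eps}.
\end{equation}
In particular, $J_3(P_n)=15M^3-45M^2+O_\eps(M^{1+\eps})$. With $\eps=0$, the first bound is false for $m=6$ and the second is false for every $k\ge3$.
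\end{theorem}

Now let $\mathbb T=\C/\Gamma$ be any flat two-torus, with Haar probability measure. An eigenfunction with positive eigenvalue has the form $F(x)=\sum_\xi a_\xi e^{2\pi i\xi\cdot x}$, where $\xi$ runs over the points of the dual lattice on a circle about the origin. Let $g_m$ be the $m$th moment of a standard Gaussian.

\begin{theorem}\label{thm:gauss}
For every $m\ge1$ there is a constant $C_m$ such that, on every flat two-torus, every real nonconstant eigenfunction with $\|F\|_2=1$ satisfies
\begin{equation}\label{eq:gauss}
 \Bigl|\int_{\mathbb T}F^m-g_m\Bigr|\le C_m\max_\xi|a_\xi|^{1/4}.
\end{equation}
Consequently $\|F\|_p\le C_p\|F\|_2$ for all eigenfunctions and all $p<\infty$, with $C_p$ independent of both the eigenvalue and the torus.
\end{theorem}

For example, $J_k(A)=(2k-1)!!\,|A|^k+O_k(|A|^{k-1/8})$ for every symmetric subset $A$ of a lattice circle. We do not claim that the exponent in \eqref{eq:gauss} is optimal; see the discussion after Theorem~\ref{thm:weighted}.

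Both theorems depend on Vojta's height inequality, proved in the recent preprint \cite{OAI}. We quote it as Theorem~\ref{thm:vojta} and do not reprove it. All our other inputs are classical. The proofs give no explicit constants.

\subsection{Background and related work}
Six-term correlations on $P_n$ arose in the study of nodal length by Krishnapur, Kurlberg and Wigman \cite{KKW}. Bombieri and Bourgain \cite{BB} proved $J_3(P_n)\ll M^{7/2}$. This was improved to $M^{3+\eps}$ by Cushman, Demeter and Wu \cite{CDW}, and to $M^3\log M$ by Li and Yung \cite{LY}. Xie and Zhang \cite{XZ} obtained the correct order $J_3(P_n)\ll M^3$. They also proved uniform $L^p$ bounds for $p<6$, extending the $L^4$ theorem of Cooke and Zygmund.

The closest work is that of L.~Zhang and W.~Zhang \cite{ZZ}. Using \cite{OAI}, they proved Bourgain's conjecture $\|F\|_p\le C_p\|F\|_2$ on the square torus for all finite $p$, and hence $J_k(P_n)\le C_kM^k$. For nondegenerate relations of even length this gives $N_m(P_n)\ll M^{m/2}$. Theorem~\ref{thm:main} lowers the exponent $m/2$ to $1+\eps$. Theorem~\ref{thm:gauss} replaces their upper bound by an asymptotic formula and makes it uniform in the torus. We do not use their theorems.

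The asymptotic formula $J_k(P_n)\sim(2k-1)!!\,M^k$ was known for a density-one set of sums of two squares \cite{BB,Bourgain}, where Bourgain used such correlation bounds to derive the random wave model. That argument relies on the bound $\exp(O_m(r))$ for unit equations in groups of rank $r$ \cite{ESS}, which is only a large power of $M$ when $n$ is squarefree. For $S$-units of $\Q(i)$, Theorem~\ref{thm:unit} improves it to $\exp(o(|S|))$.

\subsection{Heights and shared primes}
Our arithmetic tool is Proposition~\ref{prop:cover}. It is an $abc$ inequality for linear equations in which a prescribed set of primes is not counted. The price is a bounded number of exceptional subspaces. We apply Vojta's inequality to many solutions at once, so that the prescribed primes are paid for only once. This bounds the height of tangent spaces to the Zariski closure of the solutions. Passing repeatedly to the tangent variety then reduces to the case of a linear space.

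For Theorem~\ref{thm:gauss} we study an extremizer of an $\ell^q$ inequality with $q>2$. Proposition~\ref{prop:cover} forces a typical solution to involve primes that are rare for the extremizer. Most of these are shared by exactly two summands, whose polar parts cancel. A summand is determined, up to boundedly many choices, by any majority of its polar parts. It therefore shares much information with the other summands, and this closes an induction on the length.

Several ideas come from \cite{ZZ}: applying Vojta's inequality to logarithmic forms on fibre powers through an ultrafilter, separating rare from popular primes for an extremizer, and the localization in Lemma~\ref{lem:local}. Fibre powers as a source of uniformity go back to Caporaso, Harris and Mazur \cite{CHM}. The list bound in Lemma~\ref{lem:majority} is related to Silverman's gcd bounds \cite{Silverman}. The sampling in that lemma is modelled on the fingerprints of the container method \cite{KW}.

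\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and states Vojta's inequality. Section~\ref{sec:cover} proves Proposition~\ref{prop:cover}. Theorems~\ref{thm:main} and~\ref{thm:gauss} are proved in Sections~\ref{sec:main} and~\ref{sec:gauss}, which are independent of each other. Section~\ref{sec:app} treats value distributions and triple sumsets.

\section{Preliminaries}\label{sec:prelim}
\subsection{Heights and circles}
For standard facts on heights see \cite{BG}. Throughout, $K\subset\C$ is an imaginary quadratic field with discriminant $d_K$. A prime ideal $\p$ has \emph{weight} $w(\p)=\frac12\log\mathrm N\p$, and the weight of a set is the sum of the weights of its elements. Put $|x|_\p=e^{-v_\p(x)w(\p)}$ and $|x|_\infty=|x|$. The absolute heights are
\[
 h[x_1:\dots:x_m]=\sum_v\log\max_i|x_i|_v,\qquad h(x)=h[1:x].
\]
For a vector $x$ we write $h(x)=\max_ih(x_i)$.

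The \emph{support} of $x\in(K^\times)^m$ is the set of primes at which some coordinate is not a unit. Let $\rho_S(x)$ be the weight of the part of the support outside a set $S$, and put $\rho=\rho_\varnothing$. For $x\in K^\times$,
\begin{equation}\label{eq:l1}
 \rho(x)\le2h(x)=\sum_v\bigl|\log|x|_v\bigr|.
\end{equation}

The height $h(L)$ of a subspace $L\subset K^m$ is the height of its Pl\"ucker vector. Vectors are multiplied coordinatewise. For $y\in(K^\times)^m$,
\begin{equation}\label{eq:twist}
 |h(yL)-h(L)|\le m\,h(y).
\end{equation}
If $L$ is the hyperplane $\sum x_i=0$, then $h(x^{-1}L)=h[x_1:\dots:x_m]$.

If $x+y=t\ne0$ in $\C$, then
\begin{equation}\label{eq:two}
 \bar t\,x^2-(|t|^2+|x|^2-|y|^2)\,x+t|x|^2=0.
\end{equation}
Thus $t$, $|x|$ and $|y|$ leave at most two choices for $(x,y)$. In particular, every zero sum of four points on a circle about the origin splits into opposite pairs.

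\subsection{Vojta's inequality}
The following is \cite[Theorem~A]{OAI}, conjectured in \cite[Conjecture~2.3]{Vojta}.

\begin{theorem}\label{thm:vojta}
Let $V$ be a smooth projective integral variety over $\Q$ with a fixed projective model over $\Z$. Let $D$ be a reduced simple normal crossings divisor and $\mathcal L$ an ample line bundle. Given $d\ge1$ and $\eps>0$, there are a proper closed subset $Z\supset D$ and a constant $C$ such that
\[
 h_{K_V+D}(P)\le\frac1{[E:\Q]}\Bigl(\sum_{\p}\log\mathrm N\p+\log|d_E|\Bigr)+\eps h_{\mathcal L}(P)+C
\]
for all $P\in V(\overline\Q)\setminus Z$ whose field of definition $E$ has degree at most $d$. The sum is over the primes of $E$ at which $P$ meets the closure of $D$.
\end{theorem}

We use it only through the next lemma.

\begin{lemma}\label{lem:gaussmap}
Let $W\subset\Gm^N$ be an integral closed subvariety over $\Q$, and let $\eps>0$. There are a smooth dense open subset $W^0$ and a constant $C$ such that, for all $K$ and all $x\in W^0(K)$,
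\[
 h(x^{-1}T_xW)\le\rho(x)+\tfrac12\log|d_K|+\eps h(x)+C.
\]
\end{lemma}
\begin{proof}
Resolve the closure of $W$ in $(\mathbb P^1)^N$ to obtain a smooth projective $V$ on which the reduced preimage $D$ of the toric boundary has simple normal crossings. The forms $\bigwedge_{i\in I}d\log x_i$ with $|I|=\dim W$ are global sections of $K_V+D$. Their values are the Pl\"ucker coordinates of $x^{-1}T_xW$. Hence $h(x^{-1}T_xW)\le h_{K_V+D}(x)+O(1)$ on a dense open set. On such a set we also have $h_{\mathcal L}(x)\ll h(x)+1$.

Apart from finitely many fixed primes, $x$ meets $D$ only at primes in its support. Apply Theorem~\ref{thm:vojta} with $d=2$. If $E=\Q$ there is no discriminant term, and the counting term exceeds the one computed in $K$ by at most $\frac12\log|d_K|$.
\end{proof}

\section{A uniform subspace estimate}\label{sec:cover}
\begin{proposition}\label{prop:cover}
Given $m\ge2$, $A\ge1$ and $\eps>0$, there is a constant $C$ with the following property. Let $H\ge1$, and let $S$ be a set of primes of $K$ with $w(S)+\log|d_K|\le AH$. Let $L\subset K^m$ be a subspace of dimension $d\ge2$. Then the points $x\in L\cap(K^\times)^m$ with
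\begin{equation}\label{eq:bad}
 h(x)\le AH,\qquad h(x^{-1}L)>(4m)^{d-2}\rho_S(x)+\eps H
\end{equation}
lie in at most $C$ proper subspaces of $L$.
\end{proposition}

Suppose that this fails. For each $n$ there are then $K_n,H_n,S_n,L_n$, with a common value of $d$, such that the set $\mathcal X_n$ defined by \eqref{eq:bad} is not covered by $n$ proper subspaces of $L_n$. Northcott's theorem gives $H_n\to\infty$.

Fix a nonprincipal ultrafilter on the integers $n$. In the ultraproduct of the $K_n$, the classes of sequences with $h(x_n)=O(H_n)$ form a field $\F$ of characteristic zero. For vectors and subspaces over $\F$, let $\bh$ and $\br$ denote the ultralimits of $h/H_n$ and $\rho_{S_n}/H_n$. Rational numbers have $\bh=0$. Varieties below are defined over $\F$, and irreducible means geometrically irreducible.

\begin{lemma}\label{lem:fibre}
Let $Y\subset\mathbb A^m$ be closed and irreducible, and let $A',\eta>0$. The smooth points $x\in Y\cap(\F^\times)^m$ with
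\[
 \bh(x)<A',\qquad \bh(x^{-1}T_xY)>\br(x)+\eta
\]
are not Zariski dense in $Y$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Let $\mathcal X\subset\F^m$ be the ultraproduct of the sets $\mathcal X_n$. Its span $L$ has dimension $d$, and $\mathcal X$ is not covered by finitely many proper subspaces of $L$.

Call a closed irreducible cone $Y$ spanning $L$ \emph{bad} if, for some $A',\eps'>0$, it has a dense set of points $x\in(\F^\times)^m$ with
\begin{equation}\label{eq:badcone}
 \bh(x)\le A',\qquad \bh(x^{-1}L)\ge(4m)^{d-\dim Y}\br(x)+\eps'.
\end{equation}
The components of the Zariski closure of $\Q^\times\mathcal X$ are cones with dense $\F$-points. One of them spans $L$. It has dimension at least two, so it is bad. Choose a bad $Y$ of maximal dimension. Lemma~\ref{lem:fibre} shows that $Y\ne L$.

Let $Y'\subset L$ be the closure of the union of the tangent spaces $T_xY$ at smooth points. It is an irreducible cone containing $Y$. If $Y'=Y$, then $Y$ contains a linear space of its own dimension, and so $Y=L$. Thus $\dim Y'>\dim Y$. We show that $Y'$ is bad, which is a contradiction.

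Fix a small $\eta>0$. By Lemma~\ref{lem:fibre}, a dense set of smooth points $x$ satisfies both \eqref{eq:badcone} and
\[
 \bh(x^{-1}T_xY)\le t:=\br(x)+\eta.
\]
The entries of an echelon basis of $x^{-1}T_xY$ are, up to sign, ratios of Pl\"ucker coordinates with a common denominator. Hence each rational linear combination $y$ of this basis has $\bh(y)\le t$. Since $x^{-1}T_xY$ contains $(1,\dots,1)$, the combinations with no zero coordinate are dense in it. The corresponding points $yx$ are therefore dense in $Y'$ as $x$ and $y$ vary.

These points have bounded $\bh$. By \eqref{eq:l1} and \eqref{eq:twist},
\[
 \br(yx)\le\br(x)+2mt,\qquad \bh((yx)^{-1}L)\ge\bh(x^{-1}L)-mt.
\]
Put $c=(4m)^{d-\dim Y'}\ge1$. Then \eqref{eq:badcone} gives
\[
 \bh((yx)^{-1}L)-c\,\br(yx)\ge\bigl(4mc-m-(2m+1)c\bigr)\br(x)+\eps'-3mc\eta.
\]
The right side is at least $\eps'/2$ if $\eta$ is small. So $Y'$ is bad.
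\end{proof}

\subsection{Proof of Lemma~\ref{lem:fibre}}
Suppose that the points are dense. Let $k\subset\F$ be a finitely generated field of definition of $Y$, with transcendence basis $b=(b_1,\dots,b_e)$ over $\Q$.

For each countable field $k'$ with $k\subset k'\subset\F$, there is a point $x\in Y(\F)$, generic over $k'$, with
\begin{equation}\label{eq:generic}
 \bh(x^{-1}T_xY)\ge\br(x)+\eta.
\end{equation}
To see this, represent generators of the ideal of $Y$ by sequences of polynomials, defining $Y_n$. Consider the points $x_n\in Y_n$ with nonzero coordinates for which $h(x_n)<A'H_n$ and $h(x_n^{-1}T_{x_n}Y_n)>\rho_{S_n}(x_n)+\eta H_n$. They define an internal subset of $Y(\F)$ that contains our dense set. By countable saturation of the ultraproduct, it has a point outside all of the countably many proper closed subsets defined over $k'$.

Choose such points $x^{(1)},\dots,x^{(N)}$, each generic over the field generated by $k$ and its predecessors. Let $W$ be the locus over $\Q$ of $\xi=(b,x^{(1)},\dots,x^{(N)})$ in $\Gm^{e+mN}$. Then $\dim W=e+N\dim Y$. Modulo the $db_i$, the differentials of $k(\xi)$ form the direct sum of the cotangent spaces of $Y$ at the points $x^{(j)}$.

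Take those Pl\"ucker coordinates of $\xi^{-1}T_\xi W$ that use all $e$ positions of $b$ and $\dim Y$ positions from each $x^{(j)}$. Up to a common factor, they form the tensor product of the Pl\"ucker vectors of the spaces $(x^{(j)})^{-1}T_{x^{(j)}}Y$. Heights add under tensor products, so
\[
 \sum_{j=1}^N\bh\bigl((x^{(j)})^{-1}T_{x^{(j)}}Y\bigr)\le\bh(\xi^{-1}T_\xi W).
\]
Since $\xi$ is generic on $W$, its representatives lie in any given dense open subset over $\Q$ for almost all $n$. Lemma~\ref{lem:gaussmap}, with $\eps\to0$, therefore gives
\[
 \bh(\xi^{-1}T_\xi W)\le A+2e\,\bh(b)+\sum_{j=1}^N\br(x^{(j)}).
\]
Here $S_n$ and the discriminant are counted only once. With \eqref{eq:generic} we get $N\eta\le A+2e\,\bh(b)$, which is false for large $N$.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
In this section $K=\Q(i)$. We deduce the theorem from a subexponential bound for unit equations.

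\begin{theorem}\label{thm:unit}
Let $S$ be a set of $r$ primes of $K$, and let $\alpha\in(K^\times)^m$. Up to a common factor, the equation $\alpha_1u_1+\dots+\alpha_mu_m=0$ has at most $C_{m,\eps}e^{\eps r}$ nondegenerate solutions in $S$-units, for every $\eps>0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $n$ has $r$ distinct prime factors $p\equiv1\pmod4$, with exponents $\nu_p$. Then
\begin{equation}\label{eq:count}
 M=4\prod_p(\nu_p+1)\ge2^r.
\end{equation}
Ratios of points of $P_n$ are units outside the $2r$ Gaussian primes above these $p$. Theorem~\ref{thm:unit} gives $N_m(P_n)\ll_{m,\eps}M2^{\eps r}\le M^{1+\eps}$.

All points of $P_n$ have the same valuation at $1+i$, whose residue field has two elements. So every zero sum has even length. By \eqref{eq:two}, $N_4(P_n)=0$. If a zero sum of length $2k$ does not split into opposite pairs, it therefore splits into nondegenerate blocks of which one has length at least six. There are then at most $k-2$ blocks. This proves \eqref{eq:main}.

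For sharpness, let $t\ge2$ be an integer. Put $z=t^2+3+2ti$, $z'=t^2-3-4ti$ and $n_t=(t^2+1)(t^2+9)$. Then
\[
 (z,-\bar z,z,-\bar z,z',-\bar z')
\]
is a zero sum in $P_{n_t}$. It contains no opposite pair, so it is nondegenerate. Different $t$ give different ratios $z/\bar z$.

Take $n=(n_2\cdots n_{T+1})^j$. Multiplying these sextuples by the points of $P_{n/n_t}$ gives
\[
 N_6(P_n)\ge\sum_{t=2}^{T+1}|P_{n/n_t}|=(T-o(1))M\qquad(j\to\infty),
\]
by \eqref{eq:count}. As $T$ is arbitrary, $N_6(P_n)/M$ is unbounded. Appending opposite pairs shows that $J_k(P_n)-T_k(M)\ge N_6(P_n)M^{k-3}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unit}}
We first record an $abc$ inequality without exceptional set. The fact about the Gauss map in its proof is classical; compare \cite{Abramovich}.

\begin{lemma}\label{lem:abc}
Every nondegenerate zero sum $x\in(K^\times)^m$ with $x_m=1$ satisfies $h(x)\le C_m(\rho(x)+1)$.
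\end{lemma}
\begin{proof}
Let $W$ be an integral subvariety of $\{x\in\Gm^m:x_m=1,\ \sum x_i=0\}$ over $\Q$ on which no proper subsum vanishes identically. By Noetherian induction, it suffices to prove the bound on a dense open subset of each such $W$.

We claim that $\gamma(x)=x^{-1}T_xW$ is generically finite. If not, a general point $x$ of a component of $W_\C$ lies on a curve along which $\gamma$ is constant. Some coordinate has a zero on the smooth completion of this curve. The residue of $(d\log x_i)_i$ there is a nonzero integer vector $\nu\in\gamma(x)$ with $\nu_m=0$. By countability, one $\nu$ works at all smooth points of the component. The vector field $\sum\nu_ix_i\partial_i$ is then tangent to it, so $\sum\nu_i^jx_i=0$ for all $j\ge0$. Hence the proper subsum over $\{i:\nu_i=0\}$ vanishes identically, a contradiction.

Each coordinate is thus algebraic over the function field of $\gamma(W)$. So $h(x)\ll h(\gamma(x))+1$ on a dense open set. Now apply Lemma~\ref{lem:gaussmap} with small $\eps$.
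\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
We use induction on $m$. The case $m=2$ is trivial, so let $m\ge3$ and $r\ge1$. Represent a solution by $x_i=\alpha_iu_i/(\alpha_mu_m)$. This is a point of $L=\{\sum x_i=0\}$, with projective height $h[x]=h(x^{-1}L)$. We first cover the nondegenerate solutions by $O_{m,\eps}(e^{\eps r})$ proper subspaces of $L$.

Let $x^0$ be a nondegenerate solution of least height, and let $S_0$ be its support. Every solution has support in $S\cup S_0$. There are $O_m(1)$ solutions with $h[x]<1$. For any other nondegenerate $x$, let $t$ be the largest of $1$, $h[x^0]$ and the weights of the primes of $S$ in the support of $x$. Lemma~\ref{lem:abc} gives $t\le h[x]\ll_m rt$. Since $t$ takes at most $r+1$ values, the heights lie in $O_m(r\log2r)$ intervals $[H,2H)$ with $H\ge\max(1,h[x^0])$.

Fix one such interval and a small $\delta>0$. Call $\p\in S$ large if $w(\p)>H/(\delta r)$, and small otherwise. The support of $x$ has weight at most $4mH$, so it contains at most $4m\delta r$ large primes. For $\delta$ small in terms of $m$ and $\eps$, these can be chosen in at most $e^{\eps r/2}$ ways.

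For each choice, let $S'$ consist of the chosen primes, all small primes and $S_0$. Then $w(S')\le(8m+1/\delta)H$. The corresponding solutions have $\rho_{S'}(x)=0$ and $h(x^{-1}L)\ge H$. Proposition~\ref{prop:cover} covers them by $O_{m,\eps}(1)$ proper subspaces. This gives the required cover.

Each subspace of the cover satisfies a nontrivial relation $\sum_{i<m}\beta_ix_i=0$. For a solution in it, some subsum of nonzero terms of this relation is a nondegenerate zero sum. Let $J$ be its index set, so that $2\le|J|<m$. The induction hypothesis bounds the number of choices for the ratios of the $x_j$, $j\in J$. Once these ratios are fixed, merge the terms indexed by $J$ in the original equation. The result is a nondegenerate solution of a unit equation with $m-|J|+1<m$ terms, and the induction hypothesis applies again. Altogether there are $O_{m,\eps}(e^{3\eps r})$ solutions.
\end{proof}

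\section{Proof of Theorem~\ref{thm:gauss}}\label{sec:gauss}
All circles in this section are centred at the origin and have positive radius. For $s\in K$, put
\[
 \mathcal Z_m(s)=\{x\in(K^\times)^m:x_1+\dots+x_m=s,\ \ x_i+x_j\ne0\text{ for }i\ne j\}.
\]

\begin{theorem}\label{thm:weighted}
Let $q=8m/(4m-1)$. Let $a_1,\dots,a_m:K\to[0,\infty)$ each be supported on a finite subset of a circle; the radii may differ. Then
\[
 \sum_{x\in\mathcal Z_m(s)}\prod_{i=1}^ma_i(x_i)\le C_m\prod_{i=1}^m\|a_i\|_{\ell^q},
\]
where $C_m$ is independent of $K$, $s$ and the circles.
\end{theorem}

For $m\ge3$ the exponent cannot exceed $3$. To see this, let three summands run over rotations of an equilateral triangle in $\Q(\sqrt{-3})$, and fix the others. We have not been able to decide whether every $q<3$ is admissible when $m\ge4$.

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
If there are at most four frequencies, then $\|F\|_\infty\le2$ and $\max|a_\xi|\ge1/2$, so \eqref{eq:gauss} is trivial. Otherwise three frequencies are pairwise nonparallel. Divide by the first, so that they become $1$, $u$ and $b+cu$ with $b,c\in\Q^\times$. All three have modulus one, so $\operatorname{Re}u\in\Q$. The rescaled dual lattice thus lies in the imaginary quadratic field $\Q(u)$.

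Expand $\int F^m$ as a sum over zero sums of $m$ frequencies. From each tuple, remove opposite pairs until none is left. Summing over a removed pair gives a factor at most one. If $j\ge1$ entries remain, Theorem~\ref{thm:weighted} bounds their contribution by
\[
 C_j\|a\|_{8j/(4j-1)}^j\le C_j\|a\|_2^{j-1/4}\|a\|_\infty^{1/4}.
\]
For the fully paired tuples, each of the $g_m$ pairings of the positions contributes one. A tuple fits two pairings only if four entries lie in one set $\{\pm\xi\}$, and such tuples contribute $O_m(\sum|a_\xi|^4)$. This proves \eqref{eq:gauss}. The $L^p$ bounds follow by taking real and imaginary parts.
\end{proof}

Let $\mathsf E(m,\delta)$ be the following statement. For all $j\le m$, all $K$ and $s$, and all probability measures $\mu_1,\dots,\mu_j$ on $K$, each supported on a finite subset of a circle,
\begin{equation}\label{eq:E}
 \sum_{x\in\mathcal Z_j(s)}\prod_{i=1}^j\mu_i(x_i)^{1/2-\delta}\le C_{m,\delta}.
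\end{equation}
The statement becomes weaker as $\delta$ decreases.

\begin{proposition}\label{prop:step}
Let $m\ge4$ and $0<\delta\le1/14$, and assume $\mathsf E(m-1,\delta)$.
\begin{enumerate}
\item[(a)] $\mathsf E(m,\delta')$ holds for $0<\delta'<\delta/(3+4\delta)$.
\item[(b)] If $\mathsf E(j,0)$ holds for every $j$, then $\mathsf E(m,\delta')$ holds for $0<\delta'<\delta/(1+8\delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
By \eqref{eq:two}, the sum \eqref{eq:E} has at most two nonzero terms if $j\le2$. If $j=3$, any one coordinate leaves at most two choices for the others. H\"older's inequality then gives $\mathsf E(3,1/6)$.

Repeated use of (a) gives $\mathsf E(j,0)$ for every $j$. Repeated use of (b) now gives $\mathsf E(m,\delta)$ for $m\ge3$ and $\delta<1/(8m-10)$. Take $\delta=1/(8m)$ and $\mu_i=a_i^q/\|a_i\|_q^q$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}
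Put $\lambda=1/2-\delta'$, so that $3/7<\lambda<1/2$. Given $K$, $s$ and $m$ finite subsets of circles, choose probability measures $\mu_i$ on these sets to maximize
\[
 B=\sum_{x\in\mathcal Z_m(s)}\prod_i\mu_i(x_i)^\lambda.
\]
Suppose that $B\to\infty$ along a sequence of such data. For the rest of this section, $O(\cdot)$ and $o(\cdot)$ refer to this sequence.

Define a random solution $X\in\mathcal Z_m(s)$ by $\Pb(X=x)=B^{-1}\prod\mu_i(x_i)^\lambda$. Maximality in $\mu_i$ and the equality case of H\"older's inequality show that $X_i$ has law $\mu_i$. Comparing with the normalized restrictions of the $\mu_i$ to sets $E_i$ gives
\begin{equation}\label{eq:hyper}
 \Pb(X_i\in E_i\text{ for all }i)\le\prod_i\mu_i(E_i)^\lambda.
\end{equation}

\begin{lemma}\label{lem:null}
A relation $\sum\beta_iX_i=\beta_0$ over $K$ that is not a multiple of $\sum X_i=s$ has probability $O(1/B)$, uniformly in $\beta$. In particular, $\max_x\mu_i(x)=o(1)$.
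\end{lemma}
\begin{proof}
We show that the solutions of the relation contribute $O(1)$ to $B$. First consider $x_j=\gamma x_i$, where we may assume $\gamma\ne-1$. Merge these two summands into $(1+\gamma)x_i$ and drop the factor $\mu_j^\lambda$. Then $\mathsf E(m-1,\delta')$ applies, unless the merged summand cancels some $x_k$. In that case $x_i,x_j,x_k$ are fixed multiples of one another. They contribute at most one by H\"older's inequality, as $\lambda\ge1/3$. The remaining summands are handled by $\mathsf E(m-1,\delta')$.

For a general relation we may assume $\beta_m=0$ and $J=\{i\ge1:\beta_i\ne0\}\ne\varnothing$. Solutions in which two terms $\beta_ix_i$, $i\in J$, cancel have just been treated. For the rest, apply $\mathsf E(m-1,\delta')$ first to the coordinates outside $J$, with $(x_i)_{i\in J}$ fixed, and then to $(\beta_ix_i)_{i\in J}$.
\end{proof}

Let $\mu_{ij}$ be the law of $(X_i,X_j)$. Define the random variables
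\[
 \ell_i=-\log\mu_i(X_i),\qquad
 \iota_{ij}=\log\frac{\mu_{ij}(X_i,X_j)}{\mu_i(X_i)\mu_j(X_j)},\qquad
 I_i=\sum_{j\ne i}\iota_{ij}.
\]

\begin{proposition}\label{prop:info}
Fix $\eps\in(0,1)$. With probability bounded away from zero, there is an index $i$ for which one of the following holds:
\begin{enumerate}
\item[(i)] $I_i\ge\frac43(1-\eps)\ell_i$;
\item[(ii)] $I_i\ge(1-\eps)\ell_i$, and $\iota_{ij}\ge\frac12(1-\eps)\ell_i$ for some $j\ne i$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Put $\Sigma=\sum\ell_i$ and $\Delta=\delta'\Sigma-\log B$. The value taken by $X$ has probability $e^{-(\Sigma/2-\Delta)}$. If $\phi\ge0$ has sum $O(1)$ over the support of $X$, Markov's inequality gives
\begin{equation}\label{eq:markov}
 \Sigma/2-\Delta\le-\log\phi(X)+O(1)
\end{equation}
outside an event of arbitrarily small fixed probability. We use this for boundedly many $\phi$. So there is an outcome for which all these inequalities and Proposition~\ref{prop:info} hold. To simplify notation, suppose that $i=1$ and $j=2$ there.

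By $\mathsf E(m-1,\delta)$, we may take
\[
 \phi(x)=\mu_1(x_1)\prod_{k\ge2}\bigl(\mu_{1k}(x_1,x_k)/\mu_1(x_1)\bigr)^{1/2-\delta}.
\]
This gives
\begin{equation}\label{eq:conditional}
 \Delta\ge\delta\Sigma-(\tfrac12+\delta)\ell_1+(\tfrac12-\delta)I_1-O(1).
\end{equation}
In case (i) it follows that $\Delta\ge(\delta-\eps)\Sigma-O(1)$, because $\delta\le1/14$. In case (ii) it follows that
\begin{equation}\label{eq:caseii}
 \Delta\ge(\delta-\eps)\Sigma-2\delta\ell_1-O(1),
\end{equation}
and we need an upper bound for $\ell_1$.

For (a), \eqref{eq:two} allows $\phi=\prod_{k\ge3}\mu_k$. Hence $\ell_1+\ell_2\le\Sigma/2+\Delta+O(1)$. Since $\ell_2\ge\iota_{12}$, we get $\frac32\ell_1\le(\frac12+\eps)\Sigma+\Delta+O(1)$. Then \eqref{eq:caseii} gives
\[
 \Delta\ge\Bigl(\frac{\delta}{3+4\delta}-2\eps\Bigr)\Sigma-O(1).
\]

For (b), remove opposite pairs as in the proof of Theorem~\ref{thm:gauss}. The hypothesis then bounds every $L^p$ norm, $p<\infty$, of a trigonometric polynomial with spectrum on a circle in $K$ by a constant times its $L^2$ norm. By H\"older and Parseval, $\sqrt{\mu_3}*\dots*\sqrt{\mu_m}$ has bounded $\ell^2$ norm. Cauchy--Schwarz in the variable $x_1+x_2\ne0$, together with \eqref{eq:two}, allows $\phi=(\mu_{12}\prod_{k\ge3}\mu_k)^{1/2}$. Hence $\Delta\ge\iota_{12}/2-O(1)$, and so $\ell_1\le4\Delta+\eps\Sigma+O(1)$. Now \eqref{eq:caseii} gives
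\[
 \Delta\ge\Bigl(\frac{\delta}{1+8\delta}-2\eps\Bigr)\Sigma-O(1).
\]

In every case $\Delta\ge\delta'\Sigma-O(1)$ if $\eps$ is small. This says $\log B=O(1)$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:info}}
Write $\mathcal H=h[X_1:\dots:X_m:s]$. The problem is unchanged if all points and $s$ are divided by one element of $K^\times$.

\begin{lemma}\label{lem:local}
There are $\alpha,A>0$ depending only on $m$, and numbers $H\to\infty$, with the following properties after such a division. The event
\[
 \Omega=\{\mathcal H\ge H,\ h(X)\le AH\}
\]
has probability at least $\alpha/2$. Moreover $h(s)$, $h(|X_i|^2)$ and $\log|d_K|$ are $O(H)$.
\end{lemma}

We prove this in Section~\ref{sec:local}. Put
\[
 c_0=\frac1{2m(4m+4)^m},\qquad\tau=\frac1{10m},\qquad
 \mathcal C_i=\{x:\mu_i(x)>0,\ h(x)\le AH\}.
\]
Let $\theta(\p)=\max_i\mu_i\{x\in\mathcal C_i:v_\p(x)\ne0\}$. By \eqref{eq:l1}, $\sum_\p w(\p)\theta(\p)\le2mAH$.

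Fix a small $\eta>0$. Let $S$ consist of the primes with $\theta(\p)>\eta$, the supports of the numbers $|X_i|^2$, the support of $s$ if $s\ne0$, and the conjugates of all these primes. Then $w(S)=O(H)$.

Call $\p\notin S$ a \emph{triple prime} if it lies in the support of at least three $X_i$. By \eqref{eq:hyper}, the integral over $\Omega$ of the weight of the triple primes is at most
\[
 m^3\sum_{\p\notin S}w(\p)\theta(\p)^{9/7}\le2m^4A\eta^{2/7}H.
\]
Choose $\eta$ so that the part of $\Omega$ where this weight exceeds $\tau c_0H$ has probability at most $\alpha/8$.

Apply Proposition~\ref{prop:cover}, with error term $H/2$, to the zero sum $(X_1,\dots,X_m,-s)$. Omit the last coordinate if $s=0$. By Lemma~\ref{lem:null}, the exceptional subspaces have probability $o(1)$. On the rest of $\Omega$ we have $H\le(4m+4)^m\rho_S(X)+H/2$. So there is an event $\Omega'\subset\Omega$, of probability at least $\alpha/4$, on which
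\begin{equation}\label{eq:good}
 \max_i\rho_S(X_i)\ge c_0H,\qquad w(\text{triple primes})\le\tau c_0H.
\end{equation}

Let $\mathcal O_\p$ be the local ring at $\p$. For $x\in\pm\mathcal C_i$, record the polar parts of $x$ outside $S$:
\[
 \Pi(x)=\{(\p,\,x+\mathcal O_\p):\p\notin S,\ v_\p(x)<0\}.
\]
We call these pairs \emph{labels}, and give a label at $\p$ the weight $2w(\p)$. Outside $S$ we have $v_{\bar\p}(x)=-v_\p(x)$. Hence
\begin{equation}\label{eq:labels}
 w(\Pi(x))=\rho_S(x)\le2AH.
\end{equation}

On $\Omega$, let $Q_{ij}$ be the set of labels of $X_i$ whose prime lies in the support of $X_j$ and of no third coordinate. At such a prime $X_i+X_j$ is integral, so
\[
 Q_{ij}\subset\Pi(X_i)\cap\Pi(-X_j).
\]
Every pole of $X_i$ outside $S$ is a pole of another coordinate. Thus the sets $Q_{ij}$, $j\ne i$, partition the labels of $X_i$ that are not at triple primes.

Call $J\subset\{1,\dots,m\}\setminus\{i\}$ a \emph{majority} for $i$ if $\sum_{j\in J}w(Q_{ij})\ge(\frac12+\tau)\rho_S(X_i)$. The next lemma is proved in Section~\ref{sec:majority}.

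\begin{lemma}\label{lem:majority}
Fix $i$, $J$ and $\eps>0$. Let $G\subset\Omega$ be the event that $\rho_S(X_i)\ge c_0H$ and $J$ is a majority for $i$. Then $\sum_{j\in J}\iota_{ij}\ge(1-\eps)\ell_i$ on $G$, outside an event of probability $o(1)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:info}]
Work on $\Omega'$, outside the exceptional events of Lemma~\ref{lem:majority} for all $i$ and $J$. Choose $i$ with $\rho_S(X_i)\ge c_0H$, and put $\omega_j=w(Q_{ij})/\rho_S(X_i)$. By \eqref{eq:good}, $1-\tau\le\sum_j\omega_j\le1$. The set of all $j\ne i$ is thus a majority, and $I_i\ge(1-\eps)\ell_i$. If two indices form a majority, then (ii) holds.

Otherwise the two largest $\omega_j$ have sum less than $\frac12+\tau$. The second largest is then at least $(\frac12-2\tau)/m\ge3\tau$, so every $\omega_j$ is at most $\frac12-2\tau$. Start from singletons, and merge the two lightest groups as long as there are more than four groups. Each merged group has weight at most $\frac25\le\frac12-2\tau$. We end with a partition into four groups, possibly empty, whose complements are all majorities. Adding the four inequalities from Lemma~\ref{lem:majority} gives $3I_i\ge4(1-\eps)\ell_i$, which is (i).
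\end{proof}

\subsection{Proof of Lemma~\ref{lem:local}}\label{sec:local}
We adapt the argument of \cite[Lemma~3.2]{ZZ}. Choose $\alpha>0$ with $m^3(20\alpha)^{2/7}\le1/2$. Let $H$ be least such that $\Pb(\mathcal H\le H)\ge1-\alpha$. Then $\Pb(\mathcal H\ge H)\ge\alpha$. When $\mathcal H$ is bounded, $X_1/X_2$ has boundedly many possible values. So Lemma~\ref{lem:null} gives $H\to\infty$.

Put $R=3H/\alpha$. For each place $v$, take an independent Poisson process on $\mathbb R$ of intensity $1/(2R)$. Put $x,y\in K^\times$ in the same cell if, for every $v$, no point of the process separates $\log|x|_v$ from $\log|y|_v$. By \eqref{eq:l1}, this has probability $e^{-h(x/y)/R}$. Hence $X_1,\dots,X_4$ share a cell with probability at least $1-2\alpha$.

For a fixed partition into cells $E$, \eqref{eq:hyper} and H\"older's inequality bound the probability of sharing a cell by
\[
 \sum_E\prod_{i\le4}\mu_i(E)^{1/3}\le\max_E\mu_1(E)^{1/3}\le\Bigl(\sum_E\mu_1(E)^2\Bigr)^{1/6}.
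\]
Average over the partition. For an independent copy $X_1'$ of $X_1$, Jensen's inequality gives
\[
 \mathbb E\,e^{-h(X_1/X_1')/R}\ge(1-2\alpha)^6\ge1-12\alpha.
\]
So some $c\in K^\times$ satisfies $\Pb(h(X_1/c)>R)\le19\alpha$. Divide everything by $c$, and put $\beta(t)=\Pb(h(X)>t)$. Then $\beta(2R)\le20\alpha$. An outcome with $h(X_1)\le R$ and $\mathcal H\le H$ shows that $h(s)\le2R$ and $h(|X_i|^2)\le4R$.

Let $t\ge2R$. If all but two coordinates have height at most $t$, the remaining two have a nonzero sum of height $O_m(t)$. By \eqref{eq:two}, $h(X)\le C_1t$ for some $C_1=C_1(m)\ge1$. So \eqref{eq:hyper} gives
\[
 \beta(C_1t)\le m^3\beta(t)^{9/7}\le\beta(t)/2.
\]
Six iterations give $\beta(AH)\le\alpha/2$ with $A=6C_1^6/\alpha$. Hence $\Pb(\Omega)\ge\alpha/2$.

By Lemma~\ref{lem:null}, $X_1$ takes at least three values on $\Omega$. Two of them have a ratio $u\ne\pm1$, with $|u|=1$ and $h(u)\le2AH$. The minimal polynomial of $u$ over $\Z$ is $aT^2+bT+a$, with $a=e^{2h(u)}$. Therefore $|d_K|\le4a^2-b^2\le4e^{8AH}$.\qed

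\subsection{Proof of Lemma~\ref{lem:majority}}\label{sec:majority}
Take $i=1$ and put $\kappa=\tau c_0$.

\emph{Step 1: a majority of labels leaves boundedly many points.}
Let $\mathcal P$ be a set of labels of weight $O(H)$. We claim that only $O(1)$ points $x\in\mathcal C_1$ satisfy
\begin{equation}\label{eq:list}
 w(\Pi(x)\cap\mathcal P)\ge w(\Pi(x)\setminus\mathcal P)+\kappa H.
\end{equation}
Suppose there is at least one. Choose greedily $y_1,\dots,y_r\in\mathcal C_1$ such that, for every $x\in\mathcal C_1$, the sets $\Pi(y_k)$ cover $\Pi(x)\cap\mathcal P$ up to weight $\kappa H/4$. Each choice covers a new part of $\mathcal P$ of weight more than $\kappa H/4$, so $1\le r=O(1)$.

Form $S'$ by adding to $S$ the primes of $\mathcal P$, their conjugates and the supports of the $y_k$. Then $w(S')=O(H)$. For $x\notin\{y_1,\dots,y_r\}$, the points
\[
 \hat x=(1,x,x-y_1,\dots,x-y_r)
\]
lie in a fixed plane $L$, and distinct $x$ give distinct lines. The space $\hat x^{-1}L$ is spanned by $(1,\dots,1)$ and $(0,1,x/(x-y_1),\dots,x/(x-y_r))$. Proposition~\ref{prop:cover} with $d=2$ shows that all but $O(1)$ points $x\in\mathcal C_1$ satisfy
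\begin{equation}\label{eq:gcd}
 \sum_v\log\max\Bigl(1,\max_k\Bigl|\frac x{x-y_k}\Bigr|_v\Bigr)\le\rho_{S'}(\hat x)+\kappa H/4.
\end{equation}

A prime outside $S'$ that is in the support of $\hat x$ but not of $x$ contributes at least its weight to the left side. Such primes account for $\rho_{S'}(\hat x)-\rho_{S'}(x)$.

If $x$ and $y_k$ share a label at $\p$, then $u=y_k/x$ is congruent to $1$ modulo $\p$. Since $\bar u=1/u$, the same holds modulo $\bar\p$. The two primes $\p,\bar\p\in S'$ therefore contribute at least the weight of the label. Thus \eqref{eq:gcd} gives
\[
 w(\Pi(x)\cap\mathcal P)\le\rho_{S'}(x)+\kappa H/2\le w(\Pi(x)\setminus\mathcal P)+\kappa H/2.
\]
This is incompatible with \eqref{eq:list}, and the claim follows.

\emph{Step 2: sampling labels.}
For a finite sequence $\bt$ of labels, write $\bt\subset\Pi(x)$ if all its entries lie in $\Pi(x)$. Define, for $j\in J$,
\[
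 \pi_1(\bt)=\mu_1\{x\in\mathcal C_1:\bt\subset\Pi(x)\},\qquad
 \pi_j(\bt)=\mu_j\{x\in\mathcal C_j:\bt\subset\Pi(-x)\}.
\]
Let $\sigma(\bt)$ be the product of $w(p)/(4AH)$ over the entries $p$ of $\bt$. By \eqref{eq:labels},
\begin{equation}\label{eq:sigma}
 \sum_{\bt\subset\Pi(x)}\sigma(\bt)\le2,\qquad\sum_\bt\sigma(\bt)\pi_j(\bt)\le2.
\end{equation}

Put $\eps_1=\eps/(m+1)$, and fix $\zeta\in(0,1)$ with $8mA/\kappa\le\zeta^{-\eps_1/2m}$. When $\pi_1(\bt)>0$, let $\mathcal P(\bt)$ be the set of labels $p$ with $\pi_1(\bt p)\ge\zeta\pi_1(\bt)$. By \eqref{eq:labels}, $w(\mathcal P(\bt))\le2AH/\zeta$.

Given an outcome in $G$, construct random sequences $\bt_j$, $j\in J$, independently of each other. Start with the empty sequence. While $Q_{1j}\setminus\mathcal P(\bt_j)$ has weight more than $\kappa H/(2m)$, append one of its labels, chosen with probability proportional to its weight.

Each step multiplies $\pi_1(\bt_j)$ by less than $\zeta$, and $\pi_1(\bt_j)\ge\mu_1(X_1)$ throughout. So the process stops, with $\zeta^{|\bt_j|}\ge\mu_1(X_1)$. By the choice of $\zeta$,
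\begin{equation}\label{eq:sample}
 \Pb(\bt_j=\bt\mid X)\le\mu_1(X_1)^{-\eps_1/2m}\sigma(\bt).
\end{equation}

Put $\mathcal P=\bigcup_{j\in J}\mathcal P(\bt_j)$. As $J$ is a majority,
\[
 w(\Pi(X_1)\cap\mathcal P)\ge(\tfrac12+\tau)\rho_S(X_1)-\kappa H/2\ge\tfrac12\rho_S(X_1)+\kappa H/2.
\]
So $X_1$ satisfies \eqref{eq:list}. By Step 1, it belongs to a list of size $O(1)$ determined by $(\bt_j)_{j\in J}$.

\emph{Step 3: comparing probabilities.}
Let $\mu_*=\max_x\mu_1(x)$, which is $o(1)$ by Lemma~\ref{lem:null}. We show that on $G$, outside an event of probability $O(\mu_*^{\eps_1/2})$,
\begin{equation}\label{eq:twoclaims}
 \iota_{1j}\ge-\log\pi_j(\bt_j)-\eps_1\ell_1\quad(j\in J),\qquad
 -\sum_{j\in J}\log\pi_j(\bt_j)\ge(1-\eps_1)\ell_1.
\end{equation}

If the first inequality fails, then $\mu_{1j}(X_1,X_j)<\mu_1(X_1)^{1+\eps_1}\mu_j(X_j)/\pi_j(\bt_j)$. By \eqref{eq:sample} and \eqref{eq:sigma}, this has probability at most
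\[
 \sum_{x\in\mathcal C_1}\mu_1(x)^{1+\eps_1/2}\sum_{\bt\subset\Pi(x)}\sigma(\bt)
 \sum_{\substack{y\in\mathcal C_j\\ \bt\subset\Pi(-y)}}\frac{\mu_j(y)}{\pi_j(\bt)}\le2\mu_*^{\eps_1/2}.
\]

If the second fails, then $\mu_1(X_1)^{1-\eps_1}<\prod_j\pi_j(\bt_j)$. By \eqref{eq:sample}, each such value of $(X_1,(\bt_j)_j)$ has probability at most
\[
 \mu_1(X_1)^{1-\eps_1/2}\prod_j\sigma(\bt_j)\le\mu_*^{\eps_1/2}\prod_j\sigma(\bt_j)\pi_j(\bt_j).
\]
Sum over the $O(1)$ listed values of $X_1$, and then over the $\bt_j$ using \eqref{eq:sigma}. The total is $O(\mu_*^{\eps_1/2})$.

This proves \eqref{eq:twoclaims}. Adding its inequalities gives $\sum_{j\in J}\iota_{1j}\ge(1-\eps)\ell_1$.\qed

\section{Applications}\label{sec:app}
\subsection{Value distribution and the random wave model}
\begin{corollary}\label{cor:clt}
Let $F_j$ be real nonconstant eigenfunctions on flat two-tori $\mathbb T_j$, with $\|F_j\|_2=1$ and coefficients $a_{j,\xi}$ on the circle $|\xi|=R_j$. Let $x$ be uniform on $\mathbb T_j$. Then $F_j(x)$ converges in law to a standard Gaussian if and only if $\max_\xi|a_{j,\xi}|\to0$.

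Suppose that this holds and that $\sum_\xi|a_{j,\xi}|^2\delta_{\xi/R_j}$ converges weakly to $\nu$. Then the fields $y\mapsto F_j(x+y/R_j)$ converge, in finite-dimensional distributions, to the centred stationary Gaussian field with spectral measure $\nu$.
\end{corollary}
\begin{proof}
Sufficiency follows from \eqref{eq:gauss} and the method of moments. For necessity, the uniform $L^6$ bound shows that convergence in law implies $\int F_j^4\to3$. Zero sums of length four are paired, so $\int F_j^4=3-3\sum_\xi|a_{j,\xi}|^4$.

A fixed real combination $\sum_lt_lF_j(\,\cdot+y_l/R_j)$ is again an eigenfunction whose largest coefficient tends to zero. Its variance tends to $\int|\sum_lt_le^{2\pi i\theta\cdot y_l}|^2\,d\nu(\theta)$. The last assertion follows from the first and the Cram\'er--Wold theorem.
\end{proof}

In contrast with \cite{Bourgain}, no eigenvalues are excluded, and the coefficients need not be of comparable size.

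\subsection{Triple sumsets}
\begin{corollary}
For every $n$ and $\eps>0$, we have $|P_n+P_n+P_n|=M^3/6+O_\eps(M^{1+\eps})$.
\end{corollary}
\begin{proof}
After opposite points are cancelled, a formal sum of three points is a vector in $\Z^{M/2}$ of $\ell^1$ norm $1$ or $3$. There are $M^3/6+4M/3$ such vectors. Two distinct vectors with the same value give a zero sum of length six that does not split into opposite pairs. By \eqref{eq:main}, there are $O_\eps(M^{1+\eps})$ of these.
\end{proof}

Xie and Zhang \cite{XZ} had determined this cardinality up to a constant factor.

\end{document}
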